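\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym,url}

\newcommand{\Br}{\operatorname{Br}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\nr}{{\operatorname{nr}}}
\newcommand{\ra}{\longrightarrow}
\newcommand{\isom}{\cong}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\kbar}{{\overline k}}
\newcommand{\Xbar}{{\overline X}}
\newcommand{\Sbar}{{\overline S}}
\newcommand{\Tbar}{{\overline T}}
\newcommand{\Ubar}{{\overline U}}
\newcommand{\Pbar}{{\overline P}}
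\newcommand{\cDbar}{{\overline \cD}}

\newenvironment{ProofOf}[1]{\par\noindent{\em Proof of #1.}}%
                        {\hspace*{\fill}\nobreak$\Box$\par\medskip}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}

\theoremstyle{definition}
\newtheorem{Remark}[Proposition]{Remark}
\newtheorem{Example}[Proposition]{Example}

\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}

\title[Genus one fibrations]%
{On genus one fibrations and the integral Tate conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the strong form of the integral Tate conjecture for
$1$-cycles on a class of genus one fibred threefolds over finite
fields of odd characteristic. The class includes the general families
of Weierstrass curves, binary quartics, plane cubics and quadric
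intersections over any surface for which the Tate conjecture holds.
We deduce Colliot-Th\'el\`ene's conjecture on zero-cycles for the
corresponding surfaces over global function fields. The curves we need
come from points on elliptic curves of analytic rank one.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $d$ over a finite
field $k$ of characteristic $p$, and let $\ell \neq p$ be a prime. The
cycle class map gives an exact sequence
\[ \CH_1(X) \otimes \Z_\ell \ra H^{2d-2}(X,\Z_\ell(d-1)) \ra Q(X) \ra 0, \]
which we take as the definition of $Q(X)$. The integral Tate conjecture
for $1$-cycles, in its strong form, asserts that $Q(X)=0$. For a surface,
$Q(X)$ is the Tate module of the Brauer group, and this is the usual Tate
conjecture. The general case reduces to $d=3$; see \cite{CTS}. Saito
\cite{Saito} showed that the conjecture implies a local-global principle
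for zero-cycles over global function fields, itself conjectured by
Colliot-Th\'el\`ene \cite{CT}.

Most threefolds for which the conjecture has been proved are geometrically
uniruled. There are results for conic bundles \cite{PS}, for products of a
curve and a $\CH_0$-trivial surface \cite{Pir}, \cite{CTS}, and for
rationally connected varieties and fibrations \cite{Tian}, \cite{TX}.
Scavia and Suzuki \cite{SS} have recently gone beyond the uniruled case, by
proving that the third unramified cohomology group, which controls the
torsion in $Q(X)$, vanishes for certain cubes of elliptic curves.

There is also a weaker conjecture over $\kbar$. It was proved for abelian
threefolds by Totaro \cite{Totaro}, and for ordinary Calabi-Yau threefolds
by Brantner \cite{Brantner}. Schoen \cite{Sch98} showed that it would
follow in general from the Tate conjecture for all surfaces. In
\cite{Sch99} he obtained results on the Abel-Jacobi map that are
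conditional on the Tate conjecture, except for a special class of
threefolds.

In this article we prove the strong form, for $p$ odd and for every
$\ell \neq p$, for the general members of the classical families of genus
one fibrations $X \to S$. The Tate conjecture is needed only for the base
$S$, so the result is unconditional when, for example, $S$ is rational or
ruled. Among these threefolds are Calabi-Yau threefolds, and threefolds of
Kodaira dimension $2$ with arbitrarily large geometric genus. The
conjecture for arbitrary threefolds remains open.

We follow Schoen in using monodromy and the Chebotarev density theorem to
find Tate classes on surfaces in $X$. Our surfaces are the inverse images
of curves in $S$. We show that enough Tate classes occur on those surfaces
whose associated elliptic curve has analytic rank one. Such classes are
algebraic by the Gross-Zagier theorem for function fields, which we use in
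the form proved by Qiu \cite{Qiu}.

\section{Genus one fibrations}
\label{sec:fib}

From now on $p$ is odd. We put $\Lambda = \F_\ell$, and use a bar to denote
base change to $\kbar$. Let $X$ be a threefold and $S$ a surface, both
smooth, projective and geometrically connected over $k$. A {\em genus one
fibration} is a flat morphism $f : X \to S$ whose generic fibre is a smooth
geometrically connected curve of genus one. We write $\Delta \subset S$ for
the set of points with singular fibre, and $U$ for its complement. Let
$\Sigma \subset \Delta$ be the set of points whose geometric fibre is not
an irreducible curve with a node. We say that $f$ is {\em admissible} if
\begin{itemize}
\item[(A1)] the geometric fibres of $f$ are reduced, and $df$ is nowhere
zero;
\item[(A2)] $\Sigma$ is finite and $\Delta$ is infinite;
\item[(A3)] the map $f^* : H^i(\Sbar,\Lambda) \to H^i(\Xbar,\Lambda)$ has
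$1$-dimensional cokernel for $i=2$, and is injective for $i=3$.
\end{itemize}
The condition on $df$ says that the fibres have planar singularities. Near
the node of a fibre above $\Delta \setminus \Sigma$, the threefold $X$ has
an \'etale local equation $uv = a$ with $a$ a function on $S$. Since $X$
is smooth, $a$ is a local coordinate. In particular
$\Delta \setminus \Sigma$ is a smooth curve.

We put $\cF = R^1 f_* \Lambda(1)$ and
$\cK = \tau_{\ge 1} R f_* \Lambda(1)$, and keep the same names for their
pull-backs to any $S$-scheme. There is a distinguished triangle
\begin{equation}
\label{tri}
\Lambda(1) \ra R f_* \Lambda(1) \ra \cK \ra \Lambda(1)[1],
\end{equation}
and so (A3) implies that
\begin{equation}
\label{dim1}
\dim H^2(\Sbar,\cK) = 1.
\end{equation}
On $S \setminus \Sigma$ the trace map identifies $R^2 f_* \Lambda(1)$ with
$\Lambda$, and the stalks of $\cF$ inject into its generic stalk.

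\begin{Lemma}
\label{lem:ex}
Let $M$ and $M'$ be ample line bundles on $S$. Let $f : X \to S$ be a genus
one fibration of one of the following kinds.
\begin{enumerate}
\item A Weierstrass model $y^2 = x^3 + a_2 x^2 + a_4 x + a_6$ with
$a_i \in H^0(S,M^i)$.
\item A double cover $y^2 = g(x,z)$ of $\PP^1 \times S$, where $g$ is a
binary quartic with coefficients in $H^0(S,M^2)$.
\item A divisor of class $\OO(3) \boxtimes M$ in $\PP^2 \times S$.
\item A complete intersection of divisors of classes $\OO(2) \boxtimes M$
and $\OO(2) \boxtimes M'$ in $\PP^3 \times S$.
\end{enumerate}
Then {\rm (A3)} holds for every $\ell \neq p$.
\end{Lemma}
\begin{proof}
We work over $\kbar$, and write $h^1$ for the dimension of
$H^1(-,\Lambda)$. In cases (iii) and (iv) the complement of $X$ in
$\PP^n \times S$ is smooth, and is either an affine fourfold or a union of
two affine fivefolds. By Artin's vanishing theorem and duality it has
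$H^i_c = 0$ for $i \le 3$. So
$H^i(\PP^n \times S,\Lambda) \to H^i(X,\Lambda)$ is bijective for $i=2$ and
injective for $i=3$. In case (ii) the double cover $\pi$ gives an exact
sequence
\begin{equation}
\label{double}
0 \ra \Lambda \ra \pi_* \Lambda \ra j_! \cL \ra 0,
\end{equation}
where $\cL$ is a lisse sheaf of rank one on the complement of the branch
locus. This complement is a smooth affine threefold, so $H^i_c(\cL)=0$ for
$i \le 2$, and we reach the same conclusion with $n=1$. In each case (A3)
follows.

In case (i) the zero section splits~\eqref{tri}, and its class is not
pulled back from $S$. So it suffices to show that $\dim H^2(S,\cK) \le 1$.
This group is $H^2_c(X^\circ,\Lambda)$, where $X^\circ$ is the complement
of the zero section. Now $X^\circ$ is a double cover of the total space $B$
of $M^2$, branched along a trisection $\rho : R \to S$. We again
have~\eqref{double}, with $\cL$ a sheaf on $B^\circ = B \setminus R$, and
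$H^2_c(B,\Lambda) = \Lambda$. Adding a section $S_\infty$ at infinity to
$B$, and contracting it to a point $o$, gives a projective cone in which
$R$ is ample. So $O = B^\circ \cup \{o\}$ is affine. If
$u : B^\circ \to O$ is the inclusion, then $H^2_c(O,Ru_* \cL)$ is dual to
$H^4(O,u_! \cL^\vee) = 0$. Therefore $H^2_c(B^\circ,\cL)$ is a quotient of
the stalk $(R^1 u_* \cL)_o$, which we may compute on $S_\infty$ by proper
base change.

If $\ell$ is odd then $\cL$ has monodromy $-1$ around $S_\infty$. The stalk
is zero, and we are done by~\eqref{double}. If $\ell = 2$ then $\cL$ is
constant and the stalk has dimension at most $h^1(S)+1$. In the exact
sequence
\[ 0 \to H^1(R,\Lambda) \to H^2_c(B^\circ,\Lambda) \to H^2_c(B,\Lambda)
   \to H^2(R,\Lambda) \]
the last map sends the generator to $c_1(M^2) = 0$. So
$h^1(R) \le h^1(S)$. Pushing~\eqref{double} forward to $S$, with compact
supports, identifies $\cF$ with the kernel of a map
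$\rho_* \Lambda \to \Lambda$, which generically is the sum over the three
sheets. Hence $\rho_* \Lambda = \Lambda \oplus \cF$ and $H^1(S,\cF)=0$. It
follows that $H^2(S,\cK)$ injects into
$H^0(S,R^2 f_* \Lambda(1)) = \Lambda$.
\end{proof}

For the rest of the article $f$ is an admissible genus one fibration.

\begin{Lemma}
\label{lem:irr}
The lisse sheaf $\cF|_{\Ubar}$ is irreducible.
\end{Lemma}
\begin{proof}
Let $D \subset \Sbar$ be a smooth ample curve that avoids $\Sigma$ and
meets $\Delta$ transversally, in $n>0$ points. The Jacobian $E$ of the
generic fibre of $f^{-1}(D) \to D$ has reduction of type $I_1$ at these
points, and good reduction elsewhere. If the lemma is false then there is
an isogeny $E \to E'$ of degree $\ell$ over $\kbar(D)$. The Tate parameters
of $E$ are uniformisers, and so are not $\ell$th powers. Therefore $E'$ has
reduction of type $I_\ell$ at each of the $n$ points, and the minimal
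discriminants of $E$ and $E'$ have degrees $n$ and $\ell n$. But these
degrees are $12$ times the degrees of the sheaves of invariant
differentials on the N\'eron models, and an isogeny of degree prime to $p$
identifies those sheaves.
\end{proof}

\section{Statement of results}
\label{sec:stat}

Our main result compares $1$-cycles on $X$ with divisors on $S$.

\begin{Theorem}
\label{thm:main}
Let $k$ be a finite field of odd characteristic $p$, let $\ell \neq p$ be
a prime, and let $f : X \to S$ be an admissible genus one fibration
over $k$.
\begin{enumerate}
\item The map
$f_* : \CH_1(X) \otimes \Z_\ell \to \Pic(S) \otimes \Z_\ell$ is surjective.
\item The map $f_* : Q(X) \to Q(S)$ is injective.
\end{enumerate}
In particular $Q(X)$ is torsion free, and if the Tate conjecture holds for
divisors on $S$ then
\[ \CH_1(X) \otimes \Z_\ell \ra H^4(X,\Z_\ell(2)) \]
is surjective.
\end{Theorem}

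The index of a variety is the least positive degree of a zero-cycle on it.

\begin{Corollary}
\label{cor}
With $f$ as in Theorem~\ref{thm:main}, let $S \to C$ be a morphism onto a
smooth projective curve with function field $K$. Suppose that the generic
fibre $X_K$ is smooth and geometrically connected.
\begin{enumerate}
\item The surface $X_K$ and the curve $S_K$ have indices with the same
$\ell$-adic valuation.
\item Suppose that the Tate conjecture holds for divisors on $S$. Let
$(z_v) \in \prod_v \CH_0(X_{K_v})$ be orthogonal to the $\ell$-primary part
of $\Br(X_K)$ under the Brauer-Manin pairing. Then for each $n \ge 1$ there
is a zero-cycle on $X_K$ that has the same class as $z_v$ in
$H^4(X_{K_v},\mu_{\ell^n}^{\otimes 2})$ for every place $v$ of $K$.
\end{enumerate}
\end{Corollary}
\begin{proof}
Part (i) follows from Theorem~\ref{thm:main}(i) on taking degrees over $C$.
Part (ii) is Colliot-Th\'el\`ene's conjecture for $X_K$ at the prime
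$\ell$. It follows from $Q(X)=0$ by Saito's theorem \cite[(8.6)]{Saito},
\cite[Proposition~3.2]{CT}.
\end{proof}

\begin{Remark}
\label{rems}
(i) If $M$ and $M'$ are very ample then, in each family of
Lemma~\ref{lem:ex}, the members in a dense open subset are admissible for
all $\ell \neq p$. Indeed the general member is smooth by Bertini's
theorem. In the space of equations for a single fibre, those excluded by
flatness or (A1) have codimension at least $3$, and those defining neither
a smooth curve nor an irreducible nodal curve have codimension $2$. \\
(ii) The Tate conjecture for $S$ holds if $S$ is geometrically rational or
ruled, or is an abelian surface or a product of curves \cite{Tate}. \\
(iii) By \cite[Th\'eor\`eme 2.2]{CTK} the torsion subgroup of $Q(X)$ is the
quotient of $H^3_\nr(X,\Q_\ell/\Z_\ell(2))$ by its maximal divisible
subgroup. So this unramified cohomology group is divisible, whatever the
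surface $S$. Colliot-Th\'el\`ene and Kahn \cite[Question 5.4]{CTK} ask
whether it is zero. We do not prove this. \\
(iv) Condition (A3) forces the Jacobian of the generic fibre to have rank
zero. Our method needs this, since otherwise it would lead to elliptic
curves of analytic rank at least two.
\end{Remark}

\begin{Example}
Let $X \subset \PP^2 \times \PP^2$ be a smooth hypersurface of bidegree
$(3,d)$, with $d \ge 1$, viewed as a family of plane cubics. Suppose that
these cubics are all reduced curves, and that all but finitely many of the
singular ones are irreducible and nodal. The discriminant is a form of
degree $12d$, so $\Delta$ is infinite. Therefore $Q(X)=0$ for all
$\ell \neq p$. The threefold $X$ is Calabi-Yau if $d=3$, and has Kodaira
dimension $2$ if $d \ge 4$.

Next take $S = \PP^1 \times C$ and $M = \OO(2) \boxtimes M_0$, with
$\deg M_0 > 0$, in Lemma~\ref{lem:ex}(ii). Then $X_K$ is a double cover of
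$\PP^1 \times \PP^1$ branched along a curve of bidegree $(4,4)$, and when
smooth it is a $K3$ surface. Its index divides $2$. If $X \to S$ is a genus
one fibration satisfying (A1) and (A2), then Corollary~\ref{cor}(i) with
$\ell=2$ shows that $X_K$ has a zero-cycle of degree one.
\end{Example}

\section{A family of surfaces}
\label{sec:fam}

Let $L$ be a line bundle on $S$ such that $H^0(\Sbar,L) \to H^0(\xi,L)$ is
surjective for every subscheme $\xi \subset \Sbar$ of length at most $6$.
Such line bundles are very ample, and generate $\Pic(S)$. Let $P = |L|$, a
projective space over $k$ of dimension $r$. Let $\cD \subset S \times P$ be
the universal curve, and put $\cY = X \times_S \cD$. These are projective
bundles over $S$ and $X$, and so are smooth. We write $D_t$ and
$Y_t = f^{-1}(D_t)$ for their fibres above $t \in P$. Let $T \subset P$ be
the open set where $Y_t$ is smooth. For $t \in T$ the curve $D_t$ is also
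smooth.

Let $\Delta_1, \ldots, \Delta_m$ be the components of
$\Delta \setminus \Sigma$ over $\kbar$. We define
\begin{align*}
\widetilde{Z}_0 &= \{ (s,t) \in \Sbar \times \Pbar :
    D_t \text{ is singular at } s \}, \\
\widetilde{Z}_i &= \{ (s,t) \in \Delta_i \times \Pbar :
    (D_t \cdot \Delta_i)_s \ge 2 \} \qquad \text{ for } 1 \le i \le m.
\end{align*}
These are projective bundles over $\Sbar$ and $\Delta_i$, and so are
irreducible of dimension $r-1$. Let $Z_i$ be the closure of the image of
$\widetilde{Z}_i$ in $\Pbar$. By the {\em generic member} of $P$ or $Z_i$
we mean the curve above its geometric generic point.

\begin{Lemma}
\label{lem:geom}
The $Z_i$ are hypersurfaces, and $\Pbar \setminus \Tbar$ is the union of
$Z_0, \ldots, Z_m$ and a closed set of codimension at least $2$. Moreover
\begin{enumerate}
\item The generic member $D$ of $Z_i$, for $i \ge 1$, is smooth, and
$f^{-1}(D)$ has just one singular point, which is an ordinary double point.
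\item The generic member of $Z_0$ meets $\Delta$ transversally, and has
just one singular point, which is a node lying in $U$. There is a point
$t_0 \in Z_0(\kbar)$ such that $D_{t_0}$ has just one singular point, which
is a node lying in $\Delta \setminus \Sigma$.
\item The generic member of $P$, or of any $Z_i$, is irreducible and avoids
$\Sigma$. The restriction of $\cF$ to its generic point is irreducible.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $s \in D_t$, and let $\omega$ be the differential at $s$ of an equation
for $D_t$. Then $Y_t$ is singular at $x \in f^{-1}(s)$ if and only if
$f^* \omega$ vanishes at $x$. For $s \in U$ this means that $\omega=0$. For
$s \in \Delta_i$ it happens for some $x$ if and only if
$(s,t) \in \widetilde{Z}_i$. For $s \in \Sigma$ it forces $\omega$, by
(A1), to lie on one of finitely many lines. This last case contributes a
subset of $\Pbar$ of codimension at least $2$.

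By the choice of $L$, each of the following conditions on
$(s,t) \in \widetilde{Z}_i$ defines a subset of smaller dimension: $D_t$
meets $\Sigma$; it is singular or tangent to $\Delta$ at a second point;
for $i \ge 1$, it is singular at $s$ or has contact of order at least $3$
with $\Delta$ there; for $i=0$, the singularity at $s$ is not a node, or
lies on $\Delta$. This shows that the $Z_i$ are hypersurfaces, and proves
the first part of (ii). It also proves (i), since at a simple tangency
$f^{-1}(D)$ has local equation $uv = y^2$. The same count with $s$ a fixed
point of $\Delta_1$ gives $t_0$.

For (iii) we use Bertini's theorem in the following form
\cite[Th\'eor\`eme~6.3]{Jou}. If a morphism from a geometrically
irreducible variety to projective space has image of dimension at least
$2$, then the inverse image of the generic hyperplane is geometrically
irreducible. The generic member of $Z_i$ is the generic member of a linear
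system with one base point $s$, and this linear system separates the points
of $S \setminus \{s\}$. We apply the theorem to $S \setminus \{s\}$, and to
the connected Galois cover of $U \setminus \{s\}$ that trivialises $\cF$,
working over an algebraically closed field over which $s$ is defined. It
follows that the generic member is irreducible, and that restricting to it
does not change the geometric monodromy group of $\cF$. We conclude by
Lemma~\ref{lem:irr}. The proof for $P$ is the same.
\end{proof}

We write $\cD_T$ and $\cY_T$ for the parts of $\cD$ and $\cY$ above $T$.

\begin{Lemma}
\label{lem:res}
The map $H^2(\Sbar,\cK) \to H^2(\cDbar_T,\cK)$ is bijective, and the map
$H^3(S,\cK) \to H^3(\cD_T,\cK)$ is injective.
\end{Lemma}
\begin{proof}
With $\cD$ in place of $\cD_T$ both statements follow from the projective
bundle formula, since $H^0(\Sbar,\cK)=0$. Let
$W = \cDbar \setminus \cDbar_T$. It suffices to show that
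$H^i_W(\cDbar,\cK) = 0$ for $i \le 3$, since the same then holds over $k$
by the Hochschild-Serre spectral sequence. We choose a closed subset
$W' \subset W$, of codimension at least $2$ in $\cDbar$, such that
$W \setminus W'$ is a smooth divisor in $\cDbar \setminus W'$ lying above
$U$.

The inverse image of $W'$ in $\overline{\cY}$ has the same codimension as
$W'$. By purity the cohomology groups of $\cDbar$ and $\overline{\cY}$ with
these supports, and with coefficients in $\Lambda(1)$, vanish in degrees at
most $3$. In degree $4$ they have bases indexed by the components of
codimension $2$, and pull-back is injective since $f$ has reduced fibres.
So $H^i_{W'}(\cDbar,\cK)=0$ for $i \le 3$, by~\eqref{tri}.

Above $U$ the cohomology sheaves of $\cK$ are lisse. So by purity again
\[ H^i_{W \setminus W'}(\cDbar \setminus W',\cK)
   = H^{i-2}(W \setminus W',\cK(-1)). \]
This is zero for $i \le 2$, and is $H^0(W \setminus W',\cF(-1))$ for $i=3$.
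Each component of $W \setminus W'$ is a dense open subset of the universal
curve over some $Z_i$. So this last group is zero by
Lemma~\ref{lem:geom}(iii).
\end{proof}

\section{Vanishing cycles}
\label{sec:van}

Let $D$ be the generic member of $P$, and let $Y = f^{-1}(D)$. The groups
$G = \pi_1(T)$ and $G^0 = \pi_1(\Tbar)$ act on
\[ H = H^2(Y,\Z_\ell(1)) \]
preserving the intersection pairing. Let $F \in H$ be the class of a fibre.

By Lemma~\ref{lem:geom}(iii) we have $H^0(D,\cF)=0$, and so
$H^i(D,\cK)=0$ for $i \le 1$. It follows by~\eqref{tri} that
$H^1(Y,\Lambda) = H^1(D,\Lambda)$. Since $b_1(Y) \ge b_1(D)$, the group $H$
is torsion free, and by duality so is $H^3(Y,\Z_\ell)$. Therefore $H$ is a
unimodular $\Z_\ell$-lattice, and $H/\ell = H^2(Y,\Lambda(1))$. It also
follows that $F$ is non-zero in $H/\ell$, and that
\[ H^2(D,\cK) = (H/\ell)/\Lambda F. \]

Let $A \in H$ be the class of an ample line bundle on $X$. Let
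$N \subset H$ be the saturation of the lattice spanned by $F$ and $A$, and
put $V = N^\perp$. Since $F \cdot F = 0$ and $F \cdot A > 0$, the lattice
$N$ has rank $2$ and $N \cap V = 0$. The group $G$ acts trivially on $N$.
The subspaces $N/\ell$ and $V/\ell$ of $H/\ell$ are the annihilators of
each other, although they need not be complementary.

\begin{Lemma}
\label{lem:inv}
We have $(H/\ell)^{G^0} = N/\ell$.
\end{Lemma}
\begin{proof}
Let $q : \cD_T \to T$ be the projection. By~\eqref{tri} the sheaves
$R^i q_* \cK$ are lisse, and we have just seen that they vanish for
$i \le 1$. So $H^2(D,\cK)^{G^0} = H^2(\cDbar_T,\cK)$. This has dimension
$1$ by Lemma~\ref{lem:res} and~\eqref{dim1}. Hence $(H/\ell)^{G^0}$ has
dimension at most $2$.
\end{proof}

Since $\Pbar$ is simply connected, purity of the branch locus shows that
$G^0$ is topologically generated by the inertia groups along
$Z_0, \ldots, Z_m$, by which we always mean all their conjugates. We
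describe their action using Lemma~\ref{lem:geom} and
\cite[Expos\'e XV]{SGA7}.

Suppose that $i \ge 1$. Since $p$ is odd and $\cY$ is regular, the
Picard-Lefschetz formula shows that an inertia group along $Z_i$ acts on
$H$ through a group of order $2$, generated by a reflection
\[ s_\delta(x) = x + (x \cdot \delta) \delta, \qquad \text{ where }
   \delta \in H \text{ and } \delta \cdot \delta = -2. \]
We call these vectors $\delta$ the {\em roots}. They lie in $V$, and are
non-zero modulo $\ell$. Let $G^1$ be the closed subgroup of $G^0$ generated
by the inertia groups along $Z_1, \ldots, Z_m$. It is normal in $G$.

Now let $\Gamma$ be a decomposition group at $Z_0$ in the absolute Galois
group of $\kbar(P)$, and let $I \subset \Gamma$ be the inertia group. The
surface above the geometric generic point of $Z_0$ is singular along one
smooth fibre $E$ of $f$. Near $E$ the map $\cY \to \cD$ is smooth, so the
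sheaves of vanishing cycles are pulled back from those for the node of a
curve. The vanishing cycle sequence therefore gives a $\Gamma$-equivariant
map
\[ \partial : H/\ell \ra \Phi = H^1(E,\Lambda) \otimes \varepsilon, \]
where $\varepsilon$ is the quadratic character that records the action on
the two branches at the node. The group $I$ acts trivially on $\Phi$. It
also acts trivially on $\ker \partial$, which consists of the classes
coming from the special fibre.

Since $p$ is odd, the Hessian at a node is non-degenerate. So
$\widetilde{Z}_0 \to \Pbar$ is a closed immersion above a neighbourhood of
any point $t$ for which $D_t$ has one node and no other singularity. In
particular $Z_0$ is smooth at $t_0$, and $\kbar(Z_0)$ is a purely
transcendental extension of $\kbar(S)$. By Lemma~\ref{lem:irr} it follows
that $\Phi$ is an irreducible $\Gamma$-module of dimension $2$.

\begin{Proposition}
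\label{prop:roots}
We have $(H/\ell)^{G^1} = N/\ell$, and the roots span $V$.
\end{Proposition}
\begin{proof}
Let $J = (H/\ell)^{G^1}$. This is a $G^0$-module. If $\partial(J)=0$ then
$I$ and all its conjugates act trivially on $J$. So $G^0$ acts trivially,
and $J = N/\ell$ by Lemma~\ref{lem:inv}.

Otherwise $\partial(J) = \Phi$, and we seek a contradiction. By purity $J$
defines a lisse sheaf on $\Pbar \setminus Z_0$. Since $I$ acts trivially on
$\ker \partial$ and $\Phi$, it acts on $J$ through a group killed by
$\ell$. Let $\OO$ be the strict henselisation of $\Pbar$ at $t_0$, let
$b \in \OO$ be an equation for $Z_0$, and put $\OO' = \OO[b^{1/\ell}]$.
This ring is regular and strictly henselian. By Abhyankar's lemma and
purity, the absolute Galois group of $\Frac(\OO')$ acts trivially on $J$.
After conjugating, we may assume that its decomposition group at the prime
$(b^{1/\ell})$ is contained in $\Gamma$. This decomposition group acts
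trivially on $\partial(J) = \Phi$, and surjects onto the absolute Galois
group of $\Frac(\OO/b)$. The latter group therefore acts on
$H^1(E,\Lambda)$ by scalars.

On the other hand $\OO/b$ is a strict local ring of $\widetilde{Z}_0$,
which is smooth over $\Sbar$, at a point above $\Delta \setminus \Sigma$.
The inverse image of $\Delta$ is a reduced divisor through this point.
Inertia along this divisor acts on $H^1(E,\Lambda)$ by non-trivial
transvections, as for any degeneration of type $I_1$. This is the required
contradiction.

Finally, $J$ is the annihilator of the roots in $H/\ell$. So the roots span
$V/\ell$, and by Nakayama's lemma they span $V$.
\end{proof}

\section{Surfaces of analytic rank one}
\label{sec:rk1}

Let $\deg : G \to \widehat{\Z}$ be the map with kernel $G^0$, normalised so
that a Frobenius element $\phi$ at a closed point $t \in T$ has degree
$[k(t):k]$. The path used to define $\phi$ identifies $H$ with the
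cohomology of the geometric fibre at $t$. We say that $w \in H$ is {\em
algebraic at} $\phi$ if it lies in the image of
$\Pic(Y_t) \otimes \Z_\ell$.

The map $H^2(Y_t,\Z_\ell(1)) \to H^\phi$ is surjective with finite kernel,
and $Q(Y_t)$ is torsion free. So the classes algebraic at $\phi$ form a
saturated sublattice of $H^\phi$. This sublattice contains $A$ and the
class of $f^*L$, and therefore contains $N$. To find further algebraic
classes we use the following theorem. Earlier results in this direction are
due to R\"uck and Tipp \cite{RT} and Ulmer \cite{Ulmer}.

\begin{Theorem}[{Qiu \cite[\S 1.2]{Qiu}}]
\label{thm:qiu}
Let $E$ be an elliptic curve over a global function field $K$. If $L(E,s)$
has a simple zero at $s=1$, then $E(K)$ has rank one.
\end{Theorem}

We first make the fixed space of Frobenius as small as possible modulo
$\ell$, and then force a new fixed vector by changing the determinant. The
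linear algebra goes back to Scherk \cite{Scherk}. The plan is analogous to
Swinnerton-Dyer's method for pencils of genus one curves \cite{CTSS}, where
one reduces a Selmer group and then appeals to the Cassels-Tate pairing for
parity.

\begin{Lemma}
\label{lem:h}
There exists $h \in G$ of degree $1$ with $(H/\ell)^h = N/\ell$. For any
such $h$, the map $h-1 : H/N \to V$ is an isomorphism.
\end{Lemma}
\begin{proof}
We choose $h$ of degree $1$ so that $J = (H/\ell)^h$ has least dimension.
Since $h$ is an isometry, the image of $h-1$ on $H/\ell$ is $J^\perp$.
Suppose that some root $\delta$ is not orthogonal to $J$, and let
$\sigma \in G^0$ act as $s_\delta$. If $x \in H/\ell$ is fixed by
$\sigma h$, then $(h-1)x = (x \cdot \delta)\delta$. Since
$\delta \notin J^\perp$ we have $x \cdot \delta = 0$ and $x \in J$. So the
fixed space of $\sigma h$ is strictly smaller than $J$, contrary to the
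choice of $h$. Therefore $J$ is orthogonal to every root, and
$J = N/\ell$ by Proposition~\ref{prop:roots}.

Since $h$ fixes $N$, we have $(h-1)H \subset V$. The map $H/N \to V$ is
surjective modulo $\ell$, and the two lattices have the same rank.
\end{proof}

We fix such an element $h$. For each root $\delta$ we choose
$w_\delta \in H$ with $h w_\delta = w_\delta + \delta$. Taking
self-intersections gives
\begin{equation}
\label{wd}
w_\delta \cdot \delta = 1,
\end{equation}
and hence $s_\delta h w_\delta = w_\delta$. By
Proposition~\ref{prop:roots} and Lemma~\ref{lem:h}, the lattice $H$ is
spanned by $N$ and the $w_\delta$.

\begin{Proposition}
\label{prop:alg}
Let $\sigma \in G^0$ act on $H$ as the reflection in a root $\delta$, and
let $G' \subset G$ be an open subgroup. Then there is a Frobenius element
$\phi \in \sigma h G'$, and a class $w \in H$ algebraic at $\phi$, such
that $w \equiv w_\delta \pmod{\ell}$.
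\end{Proposition}
\begin{proof}
Put $g = \sigma h$. We may assume that $G'$ acts trivially on $H/\ell^2$.
We make two claims.
\begin{enumerate}
\item If $g' \in gG'$ then $H^{g'}$ has rank $3$, and contains a vector
congruent to $w_\delta$ modulo $\ell$.
\item For some $g' \in gG'$ the characteristic polynomial of $g'$ on $V$
has $1$ as a simple root.
\end{enumerate}

(i) An isometry $\gamma$ of a non-degenerate quadratic space over $\Q_\ell$
has determinant $(-1)^{\rank(\gamma-1)}$. We have $V^h=0$ and
$\det g' = \det g = -\det h$. So $V^{g'}$ has odd rank, and $H^{g'}$ is a
saturated sublattice of rank at least $3$. Since $g-h$ has rank one, the
space $(H/\ell)^{g'} = (H/\ell)^g$ has dimension at most $3$. It is
therefore the reduction of $H^{g'}$, and we have seen that it contains
$w_\delta$.

(ii) Let $V' = V \otimes \overline{\Q}_\ell$, and let $W \subset V'$ be a
$G$-stable subspace. Since $W$ is stable under the reflections, each root
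lies in $W$ or in $W^\perp$. The roots span $V'$, and so
$V' = W \oplus W^\perp$. Thus $V'$ is a semisimple $G$-module, and the
Zariski closure $\bG$ of the image of $G$ in $\operatorname{GL}(V')$ has
reductive identity component $\bG^\circ$.

Let $g = g_s g_u$ be the Jordan decomposition in $\bG$. As we are in
characteristic zero, $g_u$ lies in the identity component of the
centraliser of $g_s$. This is a connected reductive group
\cite{Steinberg}, and so its semisimple elements are dense. Therefore $g$
lies in the closure of the set of semisimple elements of $g \bG^\circ$. The
condition $\dim \ker(\gamma-1) \le 1$ is open, and by (i) it holds for
$\gamma = g$. So it holds for some semisimple $\gamma \in g\bG^\circ$. It
follows that the elements of $g \bG^\circ$ whose characteristic polynomial
does not have $1$ as a multiple root form a non-empty Zariski open set.
Since $G'$ has finite index in $G$, the image of $gG'$ meets this set.
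Together with (i) this proves (ii).

The elements $g'$ in (ii) form an open subset of $G$. By the Chebotarev
density theorem \cite{Serre} this subset contains a Frobenius element
$\phi$, at a closed point $t \in T$ for which $D_t$ avoids $\Sigma$. Let
$E$ be the Jacobian of the generic fibre of $Y_t \to D_t$. All the fibres
are smooth, or irreducible and nodal. So the Leray filtration on
$H \otimes \Q_\ell$ has graded pieces $\Q_\ell$,
$H^1(\overline{D}_t,R^1 f_* \Q_\ell(1))$ and $\Q_\ell$, where
$\overline{D}_t$ is the geometric fibre at $t$. By Grothendieck's formula
the order of vanishing of $L(E,s)$ at $s=1$ is the multiplicity of $1$ as
an eigenvalue of $\phi$ on the middle piece. By (ii) this is one, and so
$E$ has rank one by Theorem~\ref{thm:qiu}.

Some positive multiple of any rational point on $E$ is represented by a
divisor on the generic fibre of $Y_t \to D_t$. The Picard group of this
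generic fibre therefore has rank $2$, and $\Pic(Y_t)$ has rank $3$. Since
$k(t)$ is finite, $\Pic(Y_t) \otimes \Q_\ell$ injects into
$H \otimes \Q_\ell$. So the classes algebraic at $\phi$ form a saturated
sublattice of rank $3$ in $H^\phi$. The proposition now follows from (i).
\end{proof}

\begin{Corollary}
\label{cor:surj}
The map $f_* : \CH_1(X) \otimes \Z_\ell \to \Pic(S) \otimes \Z_\ell$ is
surjective.
\end{Corollary}
\begin{proof}
Since $F$ is non-zero modulo $\ell$, and $H$ is unimodular, either some
$w_\delta$ or some element of $N$ has unit intersection number with $F$. We
apply Proposition~\ref{prop:alg} with $G'$ the group of elements of degree
divisible by $\ell$. In either case we obtain a closed point $t$ with
$[k(t):k] \equiv 1 \pmod{\ell}$, and an element
$w \in \Pic(Y_t) \otimes \Z_\ell$ with $w \cdot F \in \Z_\ell^\times$.
Pushing $w$ forward to $X$, and then to $S$, gives
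$(w \cdot F) [k(t):k]$ times the class of $L$. So $L$ lies in the image.
The line bundles $L$ allowed in Section~\ref{sec:fam} generate $\Pic(S)$.
\end{proof}

\section{Classes orthogonal to curves}
\label{sec:orth}

Poincar\'e duality over the finite field $k$ gives perfect pairings
\begin{align*}
H^3(X,\Lambda(1)) \times H^4(X,\Lambda(2)) &\ra \Lambda, \\
H^3(S,\Lambda(1)) \times H^2(S,\Lambda(1)) &\ra \Lambda,
\end{align*}
for which $f^*$ and $f_*$ are adjoint. To finish the proof of
Theorem~\ref{thm:main} we determine the annihilator of the algebraic
classes on $X$.

\begin{Proposition}
\label{prop:orth}
If $\alpha \in H^3(X,\Lambda(1))$ is orthogonal to the class of every curve
on $X$, then $\alpha \in f^* H^3(S,\Lambda(1))$.
\end{Proposition}
\begin{proof}
The image of $\alpha$ in
$H^1(S \setminus \Sigma, R^2 f_* \Lambda(1))
= H^1(S \setminus \Sigma,\Lambda)$ is a character of the fundamental group.
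Its value on the Frobenius at a closed point $s$ is, up to sign, the
pairing of $\alpha$ with the curve $f^{-1}(s)$. So this character is zero.
If $D'$ is the generic member of $P$, or of one of the $Z_i$, then by
Lemma~\ref{lem:geom}(iii) it avoids $\Sigma$ and has $H^2(D',\cF)=0$. The
Leray spectral sequence then shows that $\alpha$ vanishes on $f^{-1}(D')$.

In particular $\alpha$ vanishes on $Y$. By the Leray spectral sequence for
$\cY_T \to T$ it determines a class in $H^1(G,H/\ell)$. Let $c$ be a
cocycle representing this class. It has the following two properties.
\begin{enumerate}
\item If $\tau$ belongs to an inertia group along some $Z_i$, then
$c(\tau) \in (\tau-1)(H/\ell)$.
\item If $\phi$ is a Frobenius element and $w$ is algebraic at $\phi$, then
$c(\phi) \cdot w = 0$.
\end{enumerate}
Indeed, by proper base change, $\alpha$ vanishes on the pull-back of $\cY$
to the strict henselisation of $\Pbar$ at the generic point of $Z_i$. So
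$c$ restricts to a coboundary on each inertia group, and this gives (i).
For (ii), let $t$ be the closed point corresponding to $\phi$. The
restriction of $\alpha$ to $Y_t$ lies in $H^1(k(t),H/\ell)$, and is
represented by the restriction of $c$. The Hochschild-Serre spectral
sequence respects cup products. So $c(\phi) \cdot w$ is, up to sign, the
pairing of $\alpha$ with the push-forward of a divisor class along
$Y_t \to X$, and this is zero by hypothesis.

We show that $c$ is a coboundary. The Frobenius elements are dense in $G$,
and $N$ is algebraic at each of them. So by (ii) the cocycle $c$ takes
values in $V/\ell$. By Lemma~\ref{lem:h} we may subtract a coboundary, and
so assume that $c(h)=0$.

Let $\sigma$ be an element of an inertia group along $Z_i$, with
$i \ge 1$, that acts as a reflection $s_\delta$. By (i) we have
$c(\sigma) = \lambda \delta$ for some $\lambda \in \Lambda$. Then
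$c(\sigma h) = \lambda \delta$. We apply Proposition~\ref{prop:alg} with
$G'$ so small that $c$ is constant on $\sigma h G'$. By (ii)
and~\eqref{wd} we find that
\[ 0 = c(\phi) \cdot w = \lambda \, \delta \cdot w_\delta = \lambda. \]
The zeros of a cocycle form a closed subgroup, and the elements $\sigma$
just considered topologically generate $G^1$. So $c$ vanishes on $G^1$.
Since $G^1$ is normal in $G$, it follows that $c$ takes values in
$(H/\ell)^{G^1}$. By Proposition~\ref{prop:roots} this is $N/\ell$.

Now let $\tau$ belong to an inertia group $I \subset \Gamma$ along $Z_0$.
Since $\tau$ fixes $\ker \partial$, it follows by (i) that
$c(\tau) \in (\ker \partial)^\perp$. This $\Gamma$-module is dual to
$\im \partial$, and so is either zero or irreducible of dimension $2$. But
$c(\tau) \in N/\ell$ is fixed by $\Gamma$. Therefore $c(\tau)=0$. We have
shown that $c$ vanishes on $G^0$ and on $h$, and so $c=0$.

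Since $R^i q_* \cK = 0$ for $i \le 1$, there is an exact sequence
\[ 0 \to H^1(T,R^2 q_* \cK) \to H^3(\cD_T,\cK) \to H^0(T,R^3 q_* \cK). \]
By functoriality of the Leray spectral sequence, the image of $\alpha$ in
the middle group comes from the image of $c$ in the group on the left. It
is therefore zero. By Lemma~\ref{lem:res} the image of $\alpha$ in
$H^3(S,\cK)$ is zero, and the proposition follows by~\eqref{tri}.
\end{proof}

\begin{ProofOf}{Theorem~\ref{thm:main}}
Part (i) is Corollary~\ref{cor:surj}. Let $\alpha$ be as in
Proposition~\ref{prop:orth}, and write $\alpha = f^* \beta$. By (i) the
class $\beta$ is orthogonal to every curve on $S$. So $f^*$ maps the
annihilator of the algebraic classes on $S$ onto the annihilator of the
algebraic classes on $X$. Dually, the map
\[ f_* : \frac{H^4(X,\Lambda(2))}{\im \CH_1(X)} \ra
         \frac{H^2(S,\Lambda(1))}{\im \Pic(S)} \]
is injective. These two groups contain $Q(X)/\ell$ and $Q(S)/\ell$, and so
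$f_* : Q(X)/\ell \to Q(S)/\ell$ is injective.

The $\Z_\ell$-module $Q(X)$ is finitely generated, and
$Q(S) = T_\ell \Br(S)$ is free. A minimal set of generators for $Q(X)$ maps
to a family in $Q(S)$ that is linearly independent modulo $\ell$, and hence
linearly independent over $\Z_\ell$. This proves (ii). The last statement
of the theorem follows since the Tate conjecture for $S$ says that
$Q(S)=0$.
\end{ProofOf}

\begin{Remark}
For $g \in G^0$ and $w \in H^g$, the number $c(g) \cdot w$ is the analogue
of the integral of $\alpha$ over the $3$-cycle swept out by moving $w$
around the loop $g$. Over the complex numbers this is the tube mapping
studied by Schnell \cite{Schnell}. Proposition~\ref{prop:alg} replaces the
loop by a closed point of $T$, and the tube by a curve over a finite field.
\end{Remark}

\end{document}
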